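\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Small values vs distance to hypersurfaces]{Small values of integer polynomials vs distance to hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega$ be a point of $\C^n$ and let $\tau>n+1$. Denote by $t(P)$ the size of a polynomial $P$ with integer coefficients. We show that, if $|P(\omega)|\leq\exp(-\Lambda t(P)^\tau)$ with $\Lambda$ large, then $\omega$ lies within $\exp(-c\Lambda t(Q)^\tau)$ of the zero set of an integer polynomial $Q$ with $t(Q)\leq t(P)$. Here $c>0$ depends only on $n$ and $\tau$. This is the exponent conjectured by Amoroso in 1994; it was known for $n\leq 2$ and for $\tau=n+1$. The proof uses an auxiliary differential equation satisfied by $P$. In the second part we deduce a theorem of Jarn\'{\i}k--Besicovitch type. For $n\geq 2$, the set of points of transcendence type exactly $\tau$ has infinite Hausdorff measure for the gauge $r^{2n-2}\exp(-(\log 1/r)^s)$ if $s\leq (n+1)/\tau$, and measure zero otherwise.
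\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two classical ways to measure the transcendence of a complex number. With Mahler, one bounds from below the values of integer polynomials at that number. With Koksma, one bounds from below its distance to their roots. In one variable, discriminants and resultants allow one to pass from one measure to the other. This paper deals with the same comparison in several variables.

For a non zero polynomial $P\in\Z[x_1,\dots,x_n]$, let $H(P)$ be the largest absolute value of its coefficients and let $Z(P)\subset\C^n$ be its zero set. The \emph{size} of $P$ is $t(P):=\max\{1,\deg P,\log H(P)\}$. For $\omega\in\C^n$ and real $T\geq1$ we put
\begin{equation}
\Phi_\omega(T):=\max_{t(P)\leq T}\log^+\frac1{|P(\omega)|},\qquad
\Psi_\omega(T):=\max_{t(Q)\leq T}\log^+\frac1{\dist(\omega,Z(Q))}.
\end{equation}
Both functions are non decreasing, with values in $[0,+\infty]$.

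\begin{definition}
The \emph{transcendence type} $\tau(\omega)$ is the infimum of the numbers $\tau>0$ such that $\Phi_\omega(T)\ll T^\tau$. The \emph{approximation type} $\tau^*(\omega)$ is defined in the same way from $\Psi_\omega$. The infimum of the empty set is $+\infty$.
\end{definition}

The first notion comes from Lang \cite{Lang}. The box principle gives $\tau(\omega)\geq n+1$. Nesterenko \cite{Nesterenko} showed that $\tau(\omega)\leq n+2$ almost everywhere. Amoroso \cite{A90} then proved the conjecture of Chudnovsky \cite{Chudnovsky} that $\Phi_\omega(T)\ll T^{n+1}$ almost everywhere.

A polynomial is small near its zeros, so a bound for $\Phi_\omega$ gives a bound for $\Psi_\omega$. The converse is harder, because $P(\omega)$ may be small on account of many sheets of $Z(P)$, none of which is very close to $\omega$. In \cite{A94} (see also \cite{A01}) Amoroso proved, for $n\geq2$ and $\tau\geq n+1$, that
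\[
\Psi_\omega(T)\ll T^\eta\ \Longrightarrow\ \Phi_\omega(T)\ll T^\tau,
\qquad\text{where }\eta=\max\Big\{n+\frac{\tau-2}{n-1},\ \tau-1\Big\}.
\]
He conjectured that one may take $\eta=\tau$, as in one variable. His theorem gives this when $n=2$ or $\tau=n+1$, and we know of no later improvement. We prove all the remaining cases, in an explicit form.

\begin{theorem}\label{comparison intro} (cf.\ Theorem \ref{comparison})
Let $n\geq1$, $\tau>n+1$ and
\[
B:=2n(6n)^{n+1}\frac{\tau}{\tau-n-1}.
\]
Let $\omega\in\C^n$ and $\Lambda\geq B$. Suppose that a non zero $P\in\Z[x_1,\dots,x_n]$ satisfies $|P(\omega)|\leq\exp(-\Lambda t(P)^\tau)$. Then there is a non zero $Q\in\Z[x_1,\dots,x_n]$ with $t(Q)\leq t(P)$ and
\[
\dist(\omega,Z(Q))\leq\exp\Big(-\frac{\Lambda}{B}\,t(Q)^\tau\Big).
\]
Moreover, $\Phi_\omega(T)\ll T^\tau$ if and only if $\Psi_\omega(T)\ll T^\tau$.
\end{theorem}

The constant $B$ is not bounded as $\tau$ tends to $n+1$, and we do not recover Amoroso's case $\tau=n+1$. The theorem follows from an inequality which needs no hypothesis on the growth of $\Psi_\omega$.

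\begin{theorem}\label{inequality intro} (cf.\ Theorem \ref{inequality})
Put $T_m:=\min\{T,\,6nTm^{-1/(n+1)}\}$. For every $\omega\in\C^n$ and every $T\geq 1$,
\[
\Phi_\omega(T)\leq n\sum_{1\leq m\leq T}\Psi_\omega(T_m)+8nT^2\log(2T).
\]
\end{theorem}

The proof uses no elimination theory. The box principle shows that a polynomial $P$ of size $T$ satisfies a linear differential equation in $x_n$, of order at most $m$, whose coefficients are integer polynomials of size about $Tm^{-1/(n+1)}$. Suppose that $P$ has $m$ zeros very close to $\omega$ on the line through $\omega$ parallel to the last axis. Then the equation cannot have almost constant coefficients near $\omega$, so one of its coefficients vanishes nearby. Thus a cluster of $m$ sheets of $Z(P)$ reveals a hypersurface of much smaller size at about the same distance. Trading the order of an annihilating operator against the degree of its coefficients is a familiar device in computer algebra, see for instance \cite{ChenKauers}.

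Neighborhoods of hypersurfaces are easier to measure than the sets where polynomials are small. This allows us to find how large the set of points of a given transcendence type is. For $0<s<1$ and small $r>0$, put
\begin{equation}\label{gauges}
g_s(r):=\exp\big(-(\log 1/r)^s\big),\qquad f_s(r):=r^{2n-2}g_s(r).
\end{equation}
We write $\cH^f$ for the Hausdorff measure with gauge $f$.

\begin{theorem}\label{jarnik intro} (cf.\ Theorem \ref{jarnik})
Let $n\geq2$, $\tau>n+1$ and $0<s<1$. For every non empty open set $U\subset\C^n$,
\[
\cH^{f_s}\big(\{\omega\in U:\ \tau(\omega)=\tau\}\big)=
\begin{cases}
+\infty&\text{if } s\leq (n+1)/\tau,\\
0&\text{if } s>(n+1)/\tau.
\end{cases}
\]
The same holds for the set $\{\omega\in U:\ \tau(\omega)\geq\tau\}$.
\end{theorem}

In particular, every real number larger than $n+1$ is the transcendence type of a dense set of points of $\C^n$. For $n=1$ the distribution of transcendence types was studied in \cite{A88}. The use of Hausdorff measures to produce points with an exact order of approximation goes back to Jarn\'{\i}k and, for approximation by algebraic numbers, to Baker and Schmidt \cite{BakerSchmidt}. For the lower bound we use the mass transference principle and the slicing method of Beresnevich and Velani \cite{BV,BVslicing}.

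Section \ref{tools} collects the standard facts that we need. Section \ref{clusters} contains the lemma on differential equations. The theorems are proved in Sections \ref{values} and \ref{types}, and Section \ref{conclusion} lists some questions left open.

\section{Notation and tools from diophantine approximation, complex analysis and measure theory}\label{tools}

\subsection{Polynomials and distances}
An \emph{integer polynomial} is a non zero element of $\Z[x_1,\dots,x_n]$. Distances are euclidean, and the distance to the empty set is $+\infty$.

We write $\omega=(\omega',\omega_n)$ with $\omega'\in\C^{n-1}$. For $P\in\Z[x_1,\dots,x_n]$ we put
\[
P_\omega(z):=P(\omega',\omega_n+z)\in\C[z],\qquad
\delta(P,\omega):=\inf\{|z|:\ P_\omega(z)=0\}.
\]
The analogue of $\Psi_\omega$ for distances measured along the last axis is
\[
\psi_\omega(T):=\max_{t(Q)\leq T}\log^+\frac1{\delta(Q,\omega)}.
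\]
We have $\delta(Q,\omega)\geq\dist(\omega,Z(Q))$, and a polynomial in $n-1$ variables is also a polynomial in $n$ variables. Hence
\begin{equation}\label{monotone}
\psi_\omega\leq\Psi_\omega\qquad\text{and}\qquad\Psi_{\omega'}\leq\Psi_\omega.
\end{equation}
When $n=1$ we agree that $\Phi_{\omega'}=\Psi_{\omega'}=0$.

On the ball of radius $1$ around $\omega$, the gradient of an integer polynomial $Q$ is bounded by $e^{c\,t(Q)}$, with $c$ depending only on $\omega$. The mean value inequality gives
\begin{equation}\label{easy}
\Psi_\omega(T)\leq\Phi_\omega(T)+cT.
\end{equation}

Let $k$ be a positive integer. We denote by $\mathcal A_k$ the set of polynomials of degree at most $k$ whose coefficients are integers in $[0,e^k]$. Since $\binom{k+n}{n}\geq k^n/n!$, we have
\begin{equation}\label{count}
\#\mathcal A_k>\exp(k^{n+1}/n!).
\end{equation}
The difference of two distinct elements of $\mathcal A_k$ has size at most $k$. The values at $\omega$ of the elements of $\mathcal A_k$ lie in a disk of radius $e^{O_\omega(k)}$. So the box principle gives
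\begin{equation}\label{dirichlet}
\Phi_\omega(k)\geq\frac{k^{n+1}}{2\cdot n!}-O_\omega(k).
\end{equation}

\subsection{Neighborhoods of hypersurfaces}
Let $Z\subset\C^n$ be an algebraic hypersurface of degree at most $d$. We use two classical estimates for its $(2n-2)$--dimensional volume, see \cite{Chirka}. In a ball of radius $r$ centered on $Z$, the volume is $\gg_n r^{2n-2}$ (Lelong). In any ball of radius $R$, it is $\ll_n dR^{2n-2}$.

\begin{lemma}\label{covering}
Let $0<r\leq 1\leq R$. The set of points $\omega$ with $|\omega|\leq R$ and $\dist(\omega,Z)\leq r$ is covered by $O_{n,R}(d\,r^{2-2n})$ balls of radius $3r$.
\end{lemma}

\begin{proof}
Take a maximal $2r$--separated subset of $Z\cap\{|x|\leq R+1\}$. The open balls of radius $r$ around its points are disjoint, so the two volume estimates bound their number. The balls of radius $3r$ with the same centers cover the set.
\end{proof}

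\subsection{Hausdorff measures}
A \emph{gauge} is a continuous non decreasing function, defined and positive for small $r>0$, which tends to $0$ with $r$. The following is the planar case of the mass transference principle \cite[Theorem 2]{BV}.

\begin{proposition}\label{mtp}
Let $g$ be a gauge such that $g(r)/r^2$ increases to $+\infty$ as $r$ decreases to $0$. Let $\zeta_i\in\C$ and $r_i>0$, with $r_i\to0$. Suppose that Lebesgue almost every $w\in\C$ satisfies $|w-\zeta_i|<g(r_i)^{1/2}$ for infinitely many $i$. Then, in every disk, the set of $w$ such that $|w-\zeta_i|\leq r_i$ for infinitely many $i$ has infinite $\cH^g$ measure.
\end{proposition}

We also need the slicing lemma used in \cite{BVslicing}. We recall its short proof.

\begin{lemma}\label{slicing}
Let $n\geq2$, let $g$ be a gauge and let $f(r)=r^{2n-2}g(r)$. Suppose that $E\subset\C^n$ satisfies $\cH^f(E)<\infty$. Then the slice $E_{\omega'}:=\{w:(\omega',w)\in E\}$ has finite $\cH^g$ measure for almost every $\omega'\in\C^{n-1}$.
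\end{lemma}

\begin{proof}
For each large $k$, cover $E$ by compact sets $U_{k,i}$ of diameter at most $1/k$ with $\sum_i f(\diam U_{k,i})\leq\cH^f(E)+1$. Let $\chi_{k,i}$ be the indicator function of the projection of $U_{k,i}$ to $\C^{n-1}$. Put $\varphi_k:=\sum_i g(\diam U_{k,i})\chi_{k,i}$. The integrals of the $\varphi_k$ are bounded, and $\cH^g(E_{\omega'})\leq\liminf_k\varphi_k(\omega')$. We conclude by Fatou's lemma.
\end{proof}

\section{Clusters of zeros and differential equations}\label{clusters}

This section concerns polynomials in one complex variable. A polynomial of degree at least $m$ satisfies no non trivial linear differential equation of order at most $m$ with constant coefficients. We need a local form of this fact.

\begin{lemma}\label{cluster}
Let $1\leq m\leq D$ be integers and let $\rho>0$. Let $p\in\C[z]$ be a non zero polynomial of degree at most $D$ with at least $m$ zeros, counted with multiplicity, in the disk $|z|\leq\rho$. Let $a_0,\dots,a_m\in\C[z]$ be polynomials of degree at most $D$, not all zero, such that
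\begin{equation}\label{ode}
\sum_{j=0}^m a_j\,\frac{p^{(j)}}{j!}=0.
\end{equation}
Then one of the non zero polynomials $a_j$ has a zero in the disk $|z|\leq(2D)^{8D}\rho$.
\end{lemma}

\begin{proof}
Put $K:=12D^3$, so that $K^{2D}\leq(2D)^{8D}$. Suppose that no non zero $a_j$ vanishes in the disk $|z|\leq K^{2D}\rho$.

The $D$ annuli $K^{2i}\rho<|z|\leq K^{2i+2}\rho$, for $0\leq i<D$, are disjoint. Together they contain at most $D-1$ zeros of $p$, so one of them contains none. For this value of $i$ put $r:=K^{2i+1}\rho$. Then $p$ has a certain number $M\geq m$ of zeros of modulus at most $r/K$. Its other zeros have modulus larger than $Kr$, and so do all the zeros of the non zero $a_j$.

Fix $z$ with $|z|=r$. Let $\zeta_1,\dots,\zeta_d$ be the zeros of $p$, and put $u_l:=z/(z-\zeta_l)$. If $e_j$ denotes the $j$--th elementary symmetric function, then
\[
\frac{z^jp^{(j)}(z)}{j!\,p(z)}=e_j(u_1,\dots,u_d).
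\]
Write $u_l=v_l+w_l$, where $v_l=1$ if $|\zeta_l|\leq r/K$ and $v_l=0$ otherwise. In both cases $|w_l|\leq1/(K-1)\leq2/K$. We have
\[
e_j(u_1,\dots,u_d)=\sum_{\substack{I\subset\{1,\dots,d\}\\ |I|\leq j}}
e_{j-|I|}\big((v_l)_{l\notin I}\big)\prod_{l\in I}w_l .
\]
Let $0\leq j\leq m$. The term with $I=\emptyset$ equals $\binom Mj$, which is not zero. If $|I|=k$, then
\[
0\leq e_{j-k}\big((v_l)_{l\notin I}\big)\leq\binom M{j-k}\leq D^k\binom Mj .
\]
It follows that
\begin{equation}\label{error one}
\Big|\binom Mj^{-1}\frac{z^jp^{(j)}(z)}{j!\,p(z)}-1\Big|
\leq\Big(1+\frac{2D}K\Big)^D-1\leq e^{2D^2/K}-1 .
\end{equation}
If $a_j\neq0$, then $a_j(0)\neq0$, and by factoring $a_j$ we find
\begin{equation}\label{error two}
\Big|\frac{a_j(z)}{a_j(0)}-1\Big|\leq\Big(1+\frac1K\Big)^D-1\leq e^{D/K}-1 .
\end{equation}

Put $c_j:=a_j(0)\binom Mj$. These numbers are not all zero. We divide \eqref{ode} by $p(z)$ and use \eqref{error one} and \eqref{error two}. This gives
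\[
\sum_{j=0}^m c_jz^{-j}\big(1+\epsilon_j(z)\big)=0,\qquad
|\epsilon_j(z)|\leq e^{3D^2/K}-1<\frac1{2D}\leq\frac1{m+1}.
\]
Let $\mu:=\max_j|c_j|r^{-j}>0$. We have shown that $|\sum_jc_jz^{-j}|<\mu$ at every point of the circle $|z|=r$. By Cauchy's inequalities, the maximum of this function on the circle is at least $\mu$. This is a contradiction.
\end{proof}

The lemma assumes nothing about the magnitude of the coefficients of the $a_j$. This is why its conclusion concerns a distance, and not merely a small value.

\section{From small values to small distances}\label{values}

For $T\geq1$ and an integer $m$ with $1\leq m\leq T$, we keep the notation $T_m=\min\{T,\,6nTm^{-1/(n+1)}\}$. Observe that
\begin{equation}\label{Tm}
T_m\geq T^{1/2}\qquad\text{and}\qquad T_m^{n+1}\leq(6n)^{n+1}\,\frac{T^{n+1}}m .
\end{equation}
We start by constructing the differential equation.

\begin{lemma}\label{siegel}
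Let $P$ be an integer polynomial with $t(P)\leq T$. Let $m$ and $k$ be integers in $[1,T]$ such that $k\geq5nTm^{-1/(n+1)}$. Then there are $A_0,\dots,A_m\in\Z[x_1,\dots,x_n]$, not all zero, such that
\begin{equation}\label{syzygy}
\sum_{j=0}^m\frac{A_j}{j!}\,\frac{\partial^jP}{\partial x_n^j}=0
\end{equation}
and $t(A_j)\leq k$ whenever $A_j\neq0$.
\end{lemma}

\begin{proof}
Let $(A_0,\dots,A_m)$ run through $\mathcal A_k^{m+1}$. By \eqref{count}, the number of these tuples is larger than
\[
\exp\big(mk^{n+1}/n!\big)\geq\exp\big((5n)^{n+1}T^{n+1}/n!\big).
\]
The polynomial $\frac1{j!}\partial^jP/\partial x_n^j$ has integer coefficients, bounded by $2^Te^T\leq e^{2T}$. Each $A_j$ has at most $(k+1)^n\leq e^{nT}$ terms, with coefficients at most $e^T$. Moreover $m+1\leq e^T$. So the left hand side of \eqref{syzygy} has degree at most $2T$ and integer coefficients bounded by $e^{(n+4)T}$. The number of such polynomials is at most
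\[
\big(2e^{(n+4)T}+1\big)^{(3T)^n}\leq\exp\big((n+6)3^nT^{n+1}\big).
\]
Since $(n+6)3^n\,n!\leq(5n)^{n+1}$ for every $n\geq1$, two distinct tuples give the same polynomial. Their difference has the required properties.
\end{proof}

Together with Lemma \ref{cluster}, this controls the $m$--th closest zero of $P_\omega$.

\begin{proposition}\label{mth zero}
Suppose that no integer polynomial of size at most $T$ vanishes at $\omega$. Let $P$ be an integer polynomial with $t(P)\leq T$. Let $z_1,\dots,z_d$ be the zeros of $P_\omega$, repeated with multiplicity and ordered by increasing modulus. Then, for $1\leq m\leq d$,
\[
\log^+\frac1{|z_m|}\leq\psi_\omega(T_m)+8T\log(2T).
\]
\end{proposition}

\begin{proof}
Put $k:=\lceil5nTm^{-1/(n+1)}\rceil$. Since $m\leq d\leq T$, the number inside the ceiling is at least $5$. Hence $k\leq6nTm^{-1/(n+1)}$.

If $k>T$, then $T_m=T$. The inequality holds because $\delta(P,\omega)=|z_1|\leq|z_m|$.

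If $k\leq T$, then $k\leq T_m$. Take $A_0,\dots,A_m$ as in Lemma \ref{siegel} and put $a_j:=(A_j)_\omega$. By hypothesis, $a_j\neq0$ whenever $A_j\neq0$. Restricting \eqref{syzygy} to the line $\{\omega'\}\times\C$, we obtain \eqref{ode} with $p=P_\omega$. We apply Lemma \ref{cluster} with $D=\lfloor T\rfloor$ and $\rho=|z_m|>0$. It gives a non zero $A_j$ such that $\delta(A_j,\omega)\leq(2T)^{8T}|z_m|$. Since $t(A_j)\leq T_m$, the inequality follows.
\end{proof}

\begin{theorem}\label{inequality}
Let $\omega\in\C^n$ and $T\geq1$. If no integer polynomial of size at most $T$ vanishes at $\omega$, then
\begin{equation}\label{one step}
\Phi_\omega(T)\leq\Phi_{\omega'}(T)+\sum_{1\leq m\leq T}\psi_\omega(T_m)+8T^2\log(2T).
\end{equation}
In all cases,
\begin{equation}\label{all steps}
\Phi_\omega(T)\leq n\sum_{1\leq m\leq T}\Psi_\omega(T_m)+8nT^2\log(2T).
\end{equation}
\end{theorem}

\begin{proof}
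Let $P$ and $z_1,\dots,z_d$ be as in Proposition \ref{mth zero}. Let $P_0\in\Z[x_1,\dots,x_{n-1}]$ be the leading coefficient of $P$ as a polynomial in $x_n$. We have $t(P_0)\leq T$, so $P_0(\omega')\neq0$ and
\[
|P(\omega)|=|P_0(\omega')|\prod_{m=1}^d|z_m|.
\]
We take logarithms and apply Proposition \ref{mth zero} to each $z_m$. Since $d\leq T$, this gives \eqref{one step}.

If an integer polynomial of size at most $T$ vanishes at $\omega$, then \eqref{all steps} holds because $T_1=T$ and $\Psi_\omega(T)=+\infty$. Otherwise we apply \eqref{one step} to $(\omega_1,\dots,\omega_i)$ for $i=n,n-1,\dots,1$. The numbers $T_m$ attached to $i$ variables are at most those attached to $n$ variables. So \eqref{all steps} follows from \eqref{monotone}.
\end{proof}

We can now prove the comparison with the conjectured exponent.

\begin{theorem}\label{comparison}
Let $n\geq1$ and $\tau>n+1$. Put $\theta:=\tau/(\tau-n-1)$ and $B:=2n(6n)^{n+1}\theta$. Let $\omega\in\C^n$.

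a) Let $\Lambda\geq B$, and let $P$ be an integer polynomial with $|P(\omega)|\leq\exp(-\Lambda t(P)^\tau)$. Then there is an integer polynomial $Q$ with $t(Q)\leq t(P)$ and $\dist(\omega,Z(Q))\leq\exp(-\Lambda t(Q)^\tau/B)$.

b) We have $\Phi_\omega(T)\ll T^\tau$ if and only if $\Psi_\omega(T)\ll T^\tau$.
\end{theorem}

\begin{proof}
Put $N:=(6n)^{n+1}$. For every $T\geq1$,
\begin{equation}\label{sum}
\sum_{1\leq m\leq T}T_m^\tau\leq T^\tau\int_0^\infty\min\big\{1,(N/x)^{\tau/(n+1)}\big\}\,dx=N\theta\,T^\tau .
\end{equation}
We also have
\begin{equation}\label{log}
\log(2T)\leq\Big(1+\frac1{\tau-2}\Big)T^{\tau-2}\leq\theta\,T^{\tau-2}.
\end{equation}

a) Put $T:=t(P)$ and suppose that no such $Q$ exists. Then $\Psi_\omega(S)\leq\Lambda S^\tau/B$ for $1\leq S\leq T$. By \eqref{all steps}, \eqref{sum} and \eqref{log},
\[
\Lambda T^\tau\leq\Phi_\omega(T)\leq\Big(\frac{nN\theta}B\,\Lambda+8n\theta\Big)T^\tau=\Big(\frac\Lambda2+8n\theta\Big)T^\tau .
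\]
This is impossible, since $8n\theta<B/2\leq\Lambda/2$.

b) One implication follows from \eqref{easy}. The other follows from \eqref{all steps}, \eqref{sum} and \eqref{log}.
\end{proof}

\begin{corollary}\label{types agree}
If $n\geq2$, then $\tau(\omega)=\tau^*(\omega)$ for every $\omega\in\C^n$.
\end{corollary}

\begin{proof}
By \eqref{dirichlet} and Theorem \ref{comparison} b), we have $\tau(\omega)=\max\{\tau^*(\omega),n+1\}$. It remains to exclude a bound $\Psi_\omega(T)\ll T^{n+1-\epsilon}$ with $\epsilon>0$. By \eqref{Tm}, such a bound gives $\Psi_\omega(T_m)\ll T^{n+1-\epsilon/2}/m$. Since $n\geq2$, \eqref{all steps} then gives $\Phi_\omega(T)=o(T^{n+1})$. This contradicts \eqref{dirichlet}.
\end{proof}

\section{Points of given transcendence type}\label{types}

We use the gauges $g_s$ and $f_s$ defined in \eqref{gauges}. The main result of this section is the following.

\begin{theorem}\label{jarnik}
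Let $n\geq2$, $\tau>n+1$ and $0<s<1$. Let $U\subset\C^n$ be a non empty open set. The sets $\{\omega\in U:\tau(\omega)=\tau\}$ and $\{\omega\in U:\tau(\omega)\geq\tau\}$ have infinite $\cH^{f_s}$ measure if $s\leq(n+1)/\tau$, and zero $\cH^{f_s}$ measure if $s>(n+1)/\tau$.
\end{theorem}

\subsection{The upper bound}

\begin{proposition}\label{upper}
Let $n\geq1$, $\tau>n+1$ and $(n+1)/\tau<s<1$. Then the set $\{\omega\in\C^n:\tau(\omega)\geq\tau\}$ has zero $\cH^{f_s}$ measure.
\end{proposition}

\begin{proof}
Choose $\eta$ with $(n+1)/s<\eta<\tau$, so that $\eta>n+1$. For a positive integer $T$ put $r_T:=\exp(-T^\eta)$. Fix $R\geq1$. Let $E_T$ be the set of points $\omega$ with $|\omega|\leq R$ which lie within $r_T$ of $Z(Q)$ for some integer polynomial $Q$ of size at most $T$.

Let $|\omega|\leq R$ and $\tau(\omega)\geq\tau$. By Theorem \ref{comparison} b), the bound $\Psi_\omega(T)\ll T^\eta$ fails. Since $\Psi_\omega$ is non decreasing, $\omega$ belongs to $E_T$ for infinitely many $T$.

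There are at most $\exp(O_n(T^{n+1}))$ integer polynomials of size at most $T$. By Lemma \ref{covering}, the set $E_T$ is covered by $\exp(O_{n,R}(T^{n+1}))\,r_T^{2-2n}$ balls of diameter $6r_T$. For large $T$, the sum of $f_s(\diam)$ over these balls is at most
\[
\exp\big(O_{n,R}(T^{n+1})-(T^\eta-\log6)^s\big).
\]
Since $\eta s>n+1$, this is the general term of a convergent series. Hence the set of points which belong to infinitely many $E_T$ has zero $\cH^{f_s}$ measure. As $R$ is arbitrary, the proposition follows.
\end{proof}

We have $f_s(r)\geq r^{2n}$ for small $r$. So the proposition contains the known fact that $\tau(\omega)=n+1$ for Lebesgue almost every $\omega\in\C^n$. We shall use it in dimension $n-1$.

\subsection{Approximation along a line}
To apply Proposition \ref{mtp} we need a version of \eqref{dirichlet} for distances along a line. Put
\[
h(T):=\frac{T^{n+1}}{(\log 2T)^2}.
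\]
For $n\geq2$ this function is increasing on $[1,+\infty)$.

\begin{proposition}\label{ubiquity}
Let $n\geq2$. Let $\omega\in\C^n$ have algebraically independent coordinates, and suppose that $\tau(\omega')<n+1$. Then there are infinitely many integer polynomials $Q$ with
\[
\delta(Q,\omega)<\exp\big(-h(t(Q))\big).
\]
\end{proposition}

\begin{proof}
Suppose that there are only finitely many. None of them vanishes at $\omega$, so $\psi_\omega(T)\leq h(T)+O(1)$. By \eqref{Tm},
\[
\sum_{1\leq m\leq T}\psi_\omega(T_m)\ll T+\frac{T^{n+1}}{(\log 2T)^2}\sum_{1\leq m\leq T}\frac1m=o(T^{n+1}).
\]
The two other terms on the right hand side of \eqref{one step} are also $o(T^{n+1})$, because $\tau(\omega')<n+1$ and $n\geq2$. This contradicts \eqref{dirichlet}.
\end{proof}

\subsection{Proof of Theorem \ref{jarnik}}
The case $s>(n+1)/\tau$ is Proposition \ref{upper}. For small $r$, the value $f_s(r)$ decreases as $s$ increases. So it remains to treat $s=(n+1)/\tau$. We may suppose that $U=U'\times\Delta$, where $U'\subset\C^{n-1}$ is open and $\Delta$ is a disk. Put $E:=\{\omega\in U:\tau(\omega)\geq\tau\}$.

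Almost every $\omega'\in U'$ satisfies $\tau(\omega')=n$. Fix such a point. Its coordinates are algebraically independent, so $Q(\omega',\cdot)$ has finitely many zeros for every integer polynomial $Q$. Enumerate as $(Q_i,\zeta_i)$ the pairs formed by an integer polynomial $Q$ and a zero $\zeta$ of $Q(\omega',\cdot)$. Then $t(Q_i)\to\infty$. Define $r_i$ by
\[
\log\frac1{r_i}=\big(2h(t(Q_i))\big)^{1/s}.
\]
We have $r_i\to0$ and
\[
g_s(r_i)^{1/2}=\exp\big(-h(t(Q_i))\big),\qquad \log\frac1{r_i}=t(Q_i)^{\tau+o(1)}.
\]

All but countably many $w\in\C$ are transcendental over $\Q(\omega')$. By Proposition \ref{ubiquity}, each of them satisfies $|w-\zeta_i|<g_s(r_i)^{1/2}$ for infinitely many $i$. For $r\leq 1/e$, the quotient $g_s(r)/r^2$ increases to $+\infty$ as $r$ decreases to $0$. So Proposition \ref{mtp} applies: the set of $w\in\Delta$ with $|w-\zeta_i|\leq r_i$ for infinitely many $i$ has infinite $\cH^{g_s}$ measure.

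For such a $w$, the point $\omega=(\omega',w)$ satisfies $\Psi_\omega(t(Q_i))\geq t(Q_i)^{\tau+o(1)}$ along an infinite sequence of indices $i$. Hence $\tau(\omega)=\tau^*(\omega)\geq\tau$, by Corollary \ref{types agree}. This shows that $\cH^{g_s}(E_{\omega'})=+\infty$ for almost every $\omega'\in U'$. By Lemma \ref{slicing}, $\cH^{f_s}(E)=+\infty$.

Finally, the set where $\tau(\omega)>\tau$ is the union, over the positive integers $l$, of the sets where $\tau(\omega)\geq\tau+1/l$. Since $s>(n+1)/(\tau+1/l)$, each of these has zero $\cH^{f_s}$ measure by Proposition \ref{upper}. Removing them from $E$, we find that $\{\omega\in U:\tau(\omega)=\tau\}$ has infinite $\cH^{f_s}$ measure. \qed

\section{Concluding remarks}\label{conclusion}

The measures of Mahler and Koksma thus have the same exponent in every dimension. Some finer questions remain open.

a) Can the constant $B$ of Theorem \ref{comparison} be chosen independent of $\tau$?

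At $\tau=n+1$ the sum in \eqref{all steps} becomes a harmonic sum, and our argument loses a factor $\log(2T)$. This happens because the clusters of different cardinalities are treated separately. A uniform constant would follow if one could show that their contributions add up to at most a constant times the bound that we obtain for a single cluster.

b) What is the exact gauge of the set of points for which $\limsup_{T\to\infty}\Phi_\omega(T)/T^\tau$ is positive and finite?

Theorem \ref{jarnik} does not detect powers of $\log T$. A first step would be to remove the logarithm from Proposition \ref{ubiquity}.

\begin{thebibliography}{99}

\bibitem{A88} {\sc Amoroso, F.}, \emph{On the distribution of complex numbers according to their transcendence types}, Ann. Mat. Pura Appl. (4) 151 (1988), 359--368.

\bibitem{A90} {\sc Amoroso, F.}, \emph{Polynomials with high multiplicity}, Acta Arith. 56 (1990), 345--364.

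\bibitem{A94} {\sc Amoroso, F.}, \emph{Values of polynomials with integer coefficients and distance to their common zeros}, Acta Arith. 68 (1994), 101--112.

\bibitem{A01} {\sc Amoroso, F.}, \emph{Some metric results in transcendental numbers theory}, Chapter 15 of: Introduction to algebraic independence theory (Yu. V. Nesterenko and P. Philippon, eds.), Lecture Notes in Math. 1752, Springer, Berlin, 2001.

\bibitem{BakerSchmidt} {\sc Baker, A., Schmidt, W. M.}, \emph{Diophantine approximation and Hausdorff dimension}, Proc. London Math. Soc. (3) 21 (1970), 1--11.

\bibitem{BV} {\sc Beresnevich, V., Velani, S.}, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. (2) 164 (2006), 971--992.

\bibitem{BVslicing} {\sc Beresnevich, V., Velani, S.}, \emph{Schmidt's theorem, Hausdorff measures, and slicing}, Int. Math. Res. Not. 2006, Art. ID 48794.

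\bibitem{ChenKauers} {\sc Chen, S., Kauers, M.}, \emph{Trading order for degree in creative telescoping}, J. Symbolic Comput. 47 (2012), 968--995.

\bibitem{Chirka} {\sc Chirka, E. M.}, \emph{Complex analytic sets}, Kluwer, Dordrecht, 1989.

\bibitem{Chudnovsky} {\sc Chudnovsky, G. V.}, \emph{Contributions to the theory of transcendental numbers}, Math. Surveys Monogr. 19, Amer. Math. Soc., Providence, 1984.

\bibitem{Lang} {\sc Lang, S.}, \emph{Introduction to transcendental numbers}, Addison--Wesley, Reading, 1966.

\bibitem{Nesterenko} {\sc Nesterenko, Yu. V.}, \emph{An order function for almost all numbers}, Mat. Zametki 15 (1974), 405--414.

\end{thebibliography}

\end{document}
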